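\documentclass[11pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{fullpage}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newenvironment{proof}{\noindent\emph{Proof. }}{\hfill\ensuremath{\Box}\par\medskip}

\newcommand{\aps}{\sqsubseteq}
\newcommand{\pred}{\mathrm{pred}}
\newcommand{\Eval}{\textsc{Eval}}
\newcommand{\Scan}{\textsc{Scan}}

\title{Arc-Annotated Subsequence Matching and Edit Distance\\ in Strongly Sublinear Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The nested arc-preserving subsequence problem asks whether one RNA structure can be turned into another by removing bases. Bille and G{\o}rtz showed that it can be solved in linear space, as Hirschberg had done for longest common subsequences in 1975. Going substantially below linear space has been open even for ordinary strings: for edit distance and longest common subsequence, the best known polynomial-time algorithms use $n/2^{\Theta(\sqrt{\log n})}$ space on inputs of length $n$. We show that, for every $\varepsilon>0$, all three problems can be solved exactly and deterministically in polynomial time and $O(n^{\varepsilon})$ space. The same holds for weighted edit distance, dynamic time warping, and ordered tree inclusion. We also show that edit distance and longest common subsequence can be computed in the classical $O(n^2)$ time with only $O(n^{5/6}\log n)$ space.
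\end{abstract}

\section{Introduction}
In an \emph{arc-annotated string} some pairs of symbols, or \emph{bases}, are joined by \emph{arcs}. The string is \emph{nested} if its arcs have distinct endpoints and do not cross. We write $P\aps Q$ if $Q$ can be turned into $P$ by removing bases together with their incident arcs. Deciding whether $P\aps Q$ for nested $P$ and $Q$ is the \emph{nested arc-preserving subsequence problem} (NAPS). For ordinary strings $A$ and $B$, the \emph{edit distance} is the least number of insertions, deletions, and substitutions that turn $A$ into $B$, and a \emph{longest common subsequence} (LCS) is a longest string obtainable from both by deletions.

These are basic ways of comparing biological molecules, with and without secondary structure. They are solved by dynamic programming, and on long inputs the memory for the tables is a central concern. Let $n$ be the total length of the two strings. The algorithm of Wagner and Fischer~\cite{WF} finds an optimal alignment in $O(n^2)$ time and space, and Hirschberg's technique~\cite{Hirschberg} lowers the space to $O(n)$. For NAPS, Gramm et al.~\cite{GGN} used $O(|P||Q|)$ time and space, and Bille and G{\o}rtz~\cite{BG} lowered the space to $O(n)$.

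The linear-space algorithms keep a whole row of a table in memory, and the question is whether an efficient algorithm has to. For edit distance and LCS, Savitch's method~\cite{Savitch} needs only polylogarithmic space but takes $n^{\Theta(\log n)}$ time. In polynomial time the best bound we know of is $n/2^{\Theta(\sqrt{\log n})}=n^{1-o(1)}$ space, due to Kiyomi, Horiyama, and Otachi~\cite{KHO}. It has the same form as the best bound for directed reachability~\cite{BBRS}, and in 2026 Chmel et al.~\cite{CDKMR} described any improvement as seemingly out of reach.

\subsection{Results}
We work on a word RAM with $\Theta(\log n)$-bit words. The input is read-only, the output is write-only, and space means words of working memory. All our algorithms are exact and deterministic.

\begin{theorem}\label{thm:naps}
For every constant $0<\varepsilon\le 1$, NAPS on strings of total length $n$ can be solved in time $n^{O(1/\varepsilon)}$ and space $O(n^{\varepsilon})$.
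\end{theorem}

\begin{theorem}\label{thm:align}
For every constant $0<\varepsilon\le 1$, the edit distance, an LCS, and the dynamic time warping distance of two strings of total length $n$ can be computed in time $n^{O(1/\varepsilon)}$ and space $O(n^{\varepsilon})$. Costs may be arbitrary nonnegative $O(\log n)$-bit integers given in a read-only table, and an optimal alignment can be output within the same bounds.
\end{theorem}

Thus the exponent of the space drops from $1$ to any positive constant. Ordered tree inclusion~\cite{KM} is the case of NAPS in which every base lies on an arc, so Theorem~\ref{thm:naps} covers it too. The polynomials in these two theorems are large. For unit costs we obtain a polynomial saving in space with no loss in time compared to Hirschberg's algorithm.

\begin{theorem}\label{thm:fast}
The unit-cost edit distance, an optimal alignment, and an LCS of two strings of total length $n$ can be computed in time $O(n^2)$ and space $O(n^{5/6}\log n)$.
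\end{theorem}

Under the Strong Exponential Time Hypothesis the exponent $2$ cannot be lowered, whatever the space~\cite{BI,BK}. We do not know whether Theorem~\ref{thm:fast} has an analogue for NAPS, or whether polynomial time is possible with polylogarithmic space.

\subsection{Techniques}
Each entry of a dynamic programming table has a \emph{trace}, the set of earlier entries from which its value was obtained. In our recurrences, traces do not cross. If we know the traces of two entries of a row, we can therefore recompute all entries between them while looking only at the region between the two traces.

We use this to replace a row by a \emph{sketch}. The sketch holds $O(k)$ traces, chosen so that every other entry of the row lies between two stored traces that enclose less than a $1/k$ fraction of the current area. We read the row by recursing into these regions, and by reading it repeatedly we build the sketch of the next row. For $k=n^{\Theta(\varepsilon)}$ the recursion has constant depth. A full trace is too long to store, so we record it only at $O(k)$ checkpoints. A second recursion, also of constant depth, handles the part of the recurrence between checkpoints. It needs only two entries of its input row at a time.

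For Theorem~\ref{thm:fast} we cannot afford this much recomputation. We cut the table into strips and first estimate the values on their boundaries up to an additive $O(\sqrt n)$. The estimates give an order of evaluation in which each strip, whenever it is interrupted, has only $O(\sqrt n)$ old values that can still matter. We then compute the exact values in a single sweep.

\subsection{Related Work}
Confining a dynamic program between non-crossing optimal paths is a classical way to save time; see Fuchs et al.~\cite{FKU}, Maes~\cite{Maes}, and Apostolico et al.~\cite{AALM}. So is discarding dominated candidates by means of the Monge inequality~\cite{GG}. Our recurrence for NAPS restates that of Bille and G{\o}rtz~\cite{BG}. They used the monotonicity of its rows to compress them to a linear number of bits, and we use it to show that traces do not cross. Our partition of a tree into pieces is of a standard kind~\cite{Frederickson}.

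Chakraborty and Tewari~\cite{CT} decide \emph{reachability} in layered planar graphs in polynomial time and $O(n^\varepsilon)$ space. Our second recursion follows their plan of recomputing blocks on demand, but their algorithm does not compute distances. For edit distance and LCS, much smaller space than in~\cite{KHO} was known for approximation~\cite{Cheng}, and Chmel et al.~\cite{CDKMR} showed that almost all the memory in the bound of~\cite{KHO} can be made catalytic.

\subsection{Outline}
Sec.~\ref{sec:prelim} defines a class of recurrences and their traces. Sec.~\ref{sec:rec} puts our problems in this class. Sec.~\ref{sec:alg} evaluates any such recurrence in small space and proves Theorems~\ref{thm:naps} and~\ref{thm:align}. Sec.~\ref{sec:fast} proves Theorem~\ref{thm:fast}.

\section{Preliminaries and Notation}\label{sec:prelim}
Let $[w]=\{1,\dots,w\}$. Logarithms are binary, $n$ is assumed to be sufficiently large, and a node of a tree counts as its own ancestor and descendant. Fix a \emph{width} $w\ge2$ and a totally ordered set $V$ of \emph{values} with a least element $\bot$. A \emph{table} is a function $[w]\to V$.

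\begin{definition}
An \emph{expression} is a rooted tree in which every node $v$ has a table $T_v$ and is of one of three kinds.
\begin{itemize}
\item A \emph{leaf} has a given table.
\item A \emph{local node} has one child $u$, and
\[
T_v(j)=\max_{i\in\pred_v(j)} g_{v,i,j}(T_u(i)).
\]
Each $g_{v,i,j}:V\to V$ is nondecreasing. The sets $\pred_v(j)\subseteq[w]$ are nonempty and \emph{planar}, meaning that $\max\pred_v(j)\le\min\pred_v(j')$ whenever $j<j'$.
\item A \emph{composition node} has two children $u_1,u_2$, and $T_v(j)=T_{u_2}(T_{u_1}(j))$.
\end{itemize}
\end{definition}

We consider only two types of expression. A \emph{path expression} has no composition nodes, and for this type every table is called \emph{admissible}. In a \emph{monotone expression} we have $V=[w]$ and the admissible tables are the nondecreasing ones. Here we require that the leaf tables are admissible and that the rule of each local node maps every admissible table to an admissible table. In both types all tables $T_v$ are admissible. Taking a subtree, or replacing a subtree by a leaf with an admissible table, gives an expression of the same type.

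Expressions are not stored. We call an expression \emph{implicit} if it has $O(n)$ nodes and width $O(n)$, node names and all values that occur fit in $O(1)$ words, and the following take polynomial time and $O(1)$ words: enumerating the nodes, finding the parent and children of a node, reading an entry of a leaf, testing $i\in\pred_v(j)$, and applying $g_{v,i,j}$.

An index $j$ at a node $v$ has one \emph{witness} in each child. At a local node it is the smallest $i\in\pred_v(j)$ attaining the maximum. At a composition node it is $j$ in $u_1$ and $T_{u_1}(j)$ in $u_2$. Following witnesses downwards from $j$, we reach an index $\tau_{v,u}(j)$ in every descendant $u$ of $v$, with $\tau_{v,v}(j)=j$. These indices form the \emph{trace} of $j$ at $v$.

\begin{lemma}\label{lem:trace}
Every function $\tau_{v,u}$ is nondecreasing. If $u'$ is a descendant of $u$, then $\tau_{v,u'}(j)=\tau_{u,u'}(\tau_{v,u}(j))$.
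\end{lemma}
\begin{proof}
The second claim holds by definition, so it suffices to prove the first for a child $u$ of $v$. At a local node it follows from planarity. At a composition node it holds because $T_{u_1}$ is nondecreasing.
\end{proof}

The next lemma says that entries off the trace may be forgotten.

\begin{lemma}[Lowering Lemma]\label{lem:lower}
Let $u$ be a descendant of $v$ and let $i=\tau_{v,u}(j)$. Replace the subtree of $u$ by a leaf with an admissible table $T'_u$ such that $T'_u\le T_u$ pointwise and $T'_u(i)=T_u(i)$. Then neither $T_v(j)$ nor $\tau_{v,u}(j)$ changes.
\end{lemma}
\begin{proof}
Write $T'$ for the new tables and $j_x=\tau_{v,x}(j)$ for the old trace. We go up the path from $u$ to $v$ and show for each node $x$ above $u$ that $T'_x\le T_x$, that $T'_x(j_x)=T_x(j_x)$, and that $j_x$ keeps its witnesses.

At a local node no term of any maximum increases, and the term of the old witness of $j_x$ is unchanged. That witness is thus still the smallest maximizer. At a composition node with children $x_1,x_2$, exactly one child table may have changed. For every $l$ we have $T'_{x_2}(T'_{x_1}(l))\le T_{x_2}(T'_{x_1}(l))\le T_{x_2}(T_{x_1}(l))$, since $T_{x_2}$ is nondecreasing. The entries at $j_{x_1}$ and $j_{x_2}$ are unchanged, so the value and the witnesses of $j_x$ are too.
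\end{proof}

\section{The Dynamic Programming Recurrences}\label{sec:rec}

\subsection{Arc-Annotated Strings}
Let $m=|P|\ge1$ and $w=m+1$. For $j\le l$ in $[w]$, let $P[j,l)$ consist of the bases $j,\dots,l-1$ and the arcs between them. Call $[j,l)$ \emph{good} if every arc of $P$ with its left end in $[j,l)$ also has its right end there. A substring $R$ of $Q$ is \emph{balanced} if no arc has exactly one end in $R$. For balanced $R$ define
\[
T_R(j)=\max\{\,l\ge j : [j,l)\text{ is good and }P[j,l)\aps R\,\}.
\]
Up to indexing, $T_R$ is a $\Gamma$ sequence in the sense of~\cite{BG}. We have $P\aps Q$ if and only if $T_Q(1)=m+1$.

The table $T_R$ is nondecreasing. Indeed, $T_R(j')\ge j'$ always holds, and if $j\le j'\le l=T_R(j)$, then $[j',l)$ is good and $P[j',l)\aps P[j,l)\aps R$. For the empty string, $T_R$ is the identity. For a single base $a$ it is the function $f_a$, where $f_a(j)=j+1$ if $j\le m$, $P[j]=a$, and $j$ is not the left end of an arc, and $f_a(j)=j$ otherwise.

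\begin{lemma}\label{lem:napsrec}
\begin{itemize}
\item[(i)] If $R=R_1R_2$ with $R_1,R_2$ balanced, then $T_R(j)=T_{R_2}(T_{R_1}(j))$.
\item[(ii)] If $R=aR'b$ and an arc joins $a$ and $b$, then
\[
T_R(j)=\max\{f_b(T_{R'}(j)),\ h_j(T_{R'}(j+1))\},
\]
where the second term is absent for $j=w$, and
\[
h_j(z)=\begin{cases}
z&\text{if } f_a(j)=j+1,\\
r+1&\text{if $(j,r)$ is an arc with $j<r\le z$, $P[j]=a$, and $P[r]=b$},\\
1&\text{otherwise.}
\end{cases}
\]
\end{itemize}
\end{lemma}
\begin{proof}
(i) Let $p=T_{R_1}(j)$ and $l=T_{R_2}(p)$. Then $[j,l)$ is good and no arc joins $[j,p)$ to $[p,l)$. The two embeddings can thus be concatenated, and $T_R(j)\ge l$. Conversely, let $l'=T_R(j)$ and split an embedding of $P[j,l')$ into the part $[j,p')$ mapped to $R_1$ and the part $[p',l')$ mapped to $R_2$. No arc joins the parts, so both are good. Hence $p'\le p$ and $l'\le T_{R_2}(p')\le l$.

(ii) By the argument for (i), embeddings that avoid $a$ reach exactly as far as $f_b(T_{R'}(j))$, and those that avoid $b$ as far as $T_{R'}(f_a(j))$. The latter exceeds the former only if $f_a(j)=j+1$, which is the first case of $h_j$. An embedding that uses both $a$ and $b$ maps an arc $(j,r)$ to them and $P[j+1,r)$ into $R'$. By nestedness, $[j+1,r)$ and $[j,r+1)$ are good. So such an embedding exists if and only if the two bases match and $T_{R'}(j+1)\ge r$, and it reaches $r+1$.
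\end{proof}

Rule (ii) is a local rule with the planar sets $\pred(j)=\{j,j+1\}\cap[w]$, since $f_b$ and $h_j$ are nondecreasing. We also have $h_j(z)\le f_b(z)$; in the second case this is because $f_b(z)\ge f_b(r)=r+1$. Hence, for any nondecreasing input table and $j<j'$, both terms at $j$ are at most the first term at $j'$. The rule therefore preserves admissibility.

Starting from $Q$, we apply (ii) when possible and otherwise apply (i) with the shortest nonempty balanced prefix, until only empty strings and single bases remain. This gives $O(n)$ nodes. Each is named by an interval of $Q$ and can be located by descending from the root. Thus \emph{NAPS reduces to computing one root entry of an implicit monotone expression}.

\subsection{Alignments}\label{sec:graph}
Let $n=|A|+|B|$. An alignment is a path from $(0,0)$ to $(|A|,|B|)$ with steps $(1,0)$, $(0,1)$, and $(1,1)$. Each problem in Theorem~\ref{thm:align} asks for a cheapest such path, where the cost of a step is read from the input and may be infinite. For LCS, a diagonal step costs $0$ on equal symbols and $2$ otherwise, and the other steps cost $1$. The optimum is then $n$ minus twice the length of an LCS.

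We arrange the grid in layers. The \emph{alignment graph} has the nodes $(t,x)$ with \emph{layer} $0\le t\le n$ and \emph{position} $-n\le x\le n$. If $t+x$ is even, then $(t,x)$ is a \emph{grid node} and stands for the point $(i,j)=(\frac{t+x}2,\frac{t-x}2)$. Otherwise it is a \emph{relay}. For $t\ge1$, a relay has a single incoming edge, of cost $0$, from $(t-1,x)$. A grid node has \emph{side edges} from those of $(t-1,x\pm1)$ that exist and a \emph{diagonal edge} from the relay $(t-1,x)$. These three edges represent the three steps into $(i,j)$. Of two adjacent nodes in a layer one is a relay, so the predecessor sets are planar.

Give each edge into a grid node the cost of its step, or $\infty$ if the step is not inside the rectangle $[0,|A|]\times[0,|B|]$. Give layer $0$ the value $0$ at $x=0$ and $\infty$ elsewhere. Order the values in reverse, so that $\bot=\infty$. Each further layer of distances then arises from the previous one by a local rule. Thus \emph{the optimal cost is one root entry of an implicit path expression, and its trace is an optimal alignment}.

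\section{The Algorithm}\label{sec:alg}
Fix an integer $k$ with $\max\{16,\log n\}\le k\le n$. We describe a procedure $\Eval(E,j,h)$. It takes an implicit expression $E$ with root $r$, an index $j$, and a node $h$, and returns $T_r(j)$ and $\tau_{r,h}(j)$. If $E$ has at most two nodes, it applies the definitions directly. Assume from now on that $E$ has $N\ge3$ nodes.

\subsection{Skeleton Decomposition of Expressions}
Let $\beta=\lceil N/k\rceil$. We mark some nodes, and call a node \emph{free} if it has no marked ancestor. While at least $\beta$ nodes are free, we mark a lowest node that has at least $\beta$ free descendants. Each round makes between $\beta$ and $2\beta-1$ nodes cease to be free, so there are at most $k$ rounds. Next we mark $r$ and $h$. At this point at most $k+1$ nodes have two children that both have marked descendants. We mark these nodes and their children. All of this takes polynomial time and $O(k)$ words.

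The $O(k)$ marked nodes form a tree under the ancestor relation, which we call the \emph{skeleton}. The \emph{piece} of a marked node $v$ is the set of nodes whose nearest marked ancestor is $v$. It has at most $2\beta-1$ nodes. The marked nodes are closed under lowest common ancestors, and so each marked node $v$ falls into one of three cases.
\begin{enumerate}
\item It has no skeleton child, and its piece is its whole subtree.
\item It has one skeleton child $u$. Its piece becomes an expression with at most $2\beta$ nodes once we attach a leaf in place of $u$.
\item It is a composition node and both its children are marked.
\end{enumerate}

\subsection{Manipulating Records}
For a marked node $v$, let $K_v$ be the set of its marked descendants. The \emph{record} of $j$ at $v$ consists of $T_v(j)$ and the indices $\tau_{v,u}(j)$ for $u\in K_v$. It occupies $O(k)$ words. Its \emph{mass} is
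\[
\mu_v(j)=\sum_{u\in K_v}\tau_{v,u}(j).
\]
By Lemma~\ref{lem:trace}, and since $\tau_{v,v}(j)=j$, the mass is strictly increasing in $j$.

A \emph{region} at $v$ is a family $W$ of nonempty intervals $W_u\subseteq[w]$, $u\in K_v$, such that $\tau_{u,u'}(j)\in W_{u'}$ for all $u\in K_v$, $j\in W_u$, and $u'\in K_u$. Its \emph{area} is $\sum_{u\in K_v}(|W_u|-1)$.

\begin{lemma}\label{lem:between}
For $a<b$ in $[w]$, the intervals $[\tau_{v,u}(a),\tau_{v,u}(b)]$, $u\in K_v$, form a region at $v$ of area $\mu_v(b)-\mu_v(a)\ge1$.
\end{lemma}
\begin{proof}
If $\tau_{v,u}(a)\le j\le\tau_{v,u}(b)$, then Lemma~\ref{lem:trace} gives $\tau_{v,u'}(a)\le\tau_{u,u'}(j)\le\tau_{v,u'}(b)$. The area follows from the definition of mass.
\end{proof}

We call this the region \emph{between} the records of $a$ and $b$. Given a region $W$, a \emph{pass} over $u$ delivers the records at $u$ of all indices in $W_u$, one at a time.

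\begin{lemma}\label{lem:batch}
Let $W$ be a region at $v$, let $u\in K_v$, and let $J\subseteq W_u$ have size $O(k)$. The records at $u$ of all indices in $J$ can be computed with one pass over each skeleton child of $u$ and $O(kw)$ calls of $\Eval$ on expressions with at most $2\beta$ nodes. Apart from the passes and calls, this takes polynomial time and $O(k^2)$ words.
\end{lemma}
\begin{proof}
In case 1 we call $\Eval$ on the piece of $u$ for each $j\in J$, with $h=u$. In case 3, with children $u_1,u_2$, we pick up the records of the indices $j\in J$ in a pass over $u_1$. We then pick up the records of the indices $T_{u_1}(j)$ in a pass over $u_2$. All these indices appear because $W$ is a region, and together their records give those at $u$.

In case 2, let $u'$ be the skeleton child. During a pass over $u'$ we keep, for each $j\in J$, the record of one index $c$, the \emph{champion}. Initially it is the first index delivered. When a later index $i$ arrives, let $T'$ be the least admissible table that agrees with $T_{u'}$ at $c$ and $i$. For a path expression, $T'$ is $\bot$ elsewhere. For a monotone expression, $T'(y)$ is the largest $T_{u'}(z)$ with $z\in\{c,i\}$ and $z\le y$, or $\bot$ if there is no such $z$. In both cases $T'\le T_{u'}$, and $T'$ is described by $O(1)$ words. We attach a leaf with table $T'$ to the piece of $u$ and call $\Eval$ with index $j$, taking this leaf as $h$. If the returned trace index is $i$, then $i$ becomes the champion.

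Let $i^*=\tau_{u,u'}(j)$, which lies in $W_{u'}$. By the Lowering Lemma, every call with $i^*\in\{c,i\}$ returns $i^*$. So $i^*$ becomes the champion when it arrives and is never replaced. After the pass, one more call with $i=c=i^*$ returns $T_u(j)$. The rest of the record of $j$ is copied from that of $i^*$.
\end{proof}

\subsection{The Algorithm}
The procedure $\Scan(v,W)$ takes a region $W$ at $v$ of area $\alpha\ge1$ and performs a pass over $v$. For $u\in K_v$ and $j\in W_u$, define the \emph{bucket number} of $j$ as
\[
\Bigl\lfloor \frac{k}{\alpha}\Bigl(\mu_u(j)-\sum_{u'\in K_u}\min W_{u'}\Bigr)\Bigr\rfloor .
\]
It is nondecreasing in $j$, and it lies in $\{0,\dots,k\}$ because $W$ is a region. So it divides $W_u$ into at most $k+1$ intervals, the \emph{buckets}. Two masses in the same bucket differ by less than $\alpha/k$. The \emph{sketch} of $u$ consists of the records of the first and last index of each bucket. We use two operations.

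\paragraph{Making a pass from a sketch.} Go through the buckets $[a,b]$ of $u$. If $a=b$, deliver the stored record. Otherwise call $\Scan$ at $u$ on the region between the records of $a$ and $b$, and deliver what it delivers. By Lemma~\ref{lem:between}, each of these at most $k+1$ calls has area less than $\alpha/k$.

\paragraph{Building a sketch.} Suppose the sketches of the skeleton children of $u$ are known, so that we can make passes over them. For each $p\in[k]$, use binary search to find the first index of $W_u$ with bucket number at least $p$, if there is one. Run the $k$ searches simultaneously. Each of the $O(\log n)$ rounds needs at most $k$ records, which one application of Lemma~\ref{lem:batch} provides. A last application gives the records of the bucket ends.

\medskip\noindent
$\Scan(v,W)$ builds the sketches of all nodes in $K_v$ from the bottom up and then makes a pass from the sketch of $v$. $\Eval(E,j,h)$ computes the skeleton and calls $\Scan$ at the root with $W_u=[w]$ for all marked $u$. Since $h$ is marked, the record of $j$ contains the answer.

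\subsection{Analysis}
Correctness follows by induction on $N$ and, for a fixed expression, by induction on the area.

Let $d=\log n/\log k$, so that $1\le d\le k$. A recursive call of $\Eval$ has at most $2$ nodes if $N\le k$, and at most $4N/k\le N/\sqrt k$ nodes otherwise. Calls of $\Eval$ are therefore nested to depth $O(d)$. An attached leaf is always the node $h$ of its call and is thus marked. It follows that every expression that arises is a subtree of the original one in which at most one subtree is replaced by a leaf. It is described by $O(1)$ words and is implicit, with a polynomial access time that does not depend on the depth of the call.

Now consider one call of $\Eval$, leaving out its recursive calls of $\Eval$. The initial area is $O(kn)$, and each nested call of $\Scan$ divides it by more than $k$. So $\Scan$ is nested to depth $O(d)$. One call of $\Scan$ makes $O(k\log n)$ passes and hence $O(k^2\log n)=k^{O(1)}$ direct calls of $\Scan$. In total there are $k^{O(d)}=n^{O(1)}$ calls of $\Scan$. By Lemma~\ref{lem:batch} they do $n^{O(1)}$ work and make $n^{O(1)}$ calls of $\Eval$, with exponents independent of $k$. Over all $O(d)$ levels of $\Eval$ the time is $n^{O(d)}$.

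A call of $\Scan$ holds $O(k)$ sketches of $O(k)$ records each, which is $O(k^3)$ words. Processing a delivered record may call $\Eval$, but that call does not use the suspended passes and ends before they resume. The unfinished calls thus form a single stack of $O(d^2)$ frames, and the space is $O(k^3d^2)=O(k^5)$. We summarize the section in a lemma.

\begin{lemma}\label{lem:main}
Let $\max\{16,\log n\}\le k\le n$. Any root entry of an implicit path expression or monotone expression, and any index of its trace, can be computed in time $n^{O(\log n/\log k)}$ and space $O(k^5)$.
\end{lemma}

Take $k=\lceil n^{\varepsilon/5}\rceil$ and apply the lemma to the expressions of Sec.~\ref{sec:rec}. To output an alignment, ask for the trace index in each layer in turn. This proves Theorems~\ref{thm:naps} and~\ref{thm:align}.

\section{Returning to Quadratic Time}\label{sec:fast}
We now prove Theorem~\ref{thm:fast}. It is convenient to make all costs in the alignment graph finite. Every side edge costs $1$. The diagonal edge into $(i,j)\in[1,|A|]\times[1,|B|]$ costs $0$ if $A[i]=B[j]$, and otherwise $1$ for edit distance and $2$ for LCS. All other diagonal edges cost $2$. A path may start at any node $(0,x)$ at an initial cost of $|x|$. Let $D(v)$ be the least cost of a path to the node $v$.

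\begin{lemma}\label{lem:lip}
The cheapest paths to the point $(|A|,|B|)$ are exactly the optimal alignments. At adjacent positions of a layer, the values of $D$ differ by at most $1$.
\end{lemma}
\begin{proof}
On a path from position $x$ of layer $0$ to $(|A|,|B|)$, take the last grid node with $\min\{i,j\}\le0$, and let $t$ be its layer. It has $\min\{i,j\}=0$. The path pays at least $|x|+t$ to get there, while the path along the axis from the origin pays $t$. So cheapest paths start at the origin, and such paths are alignments.

For the second claim, layer $0$ is clear, and a later relay has the value of its predecessor. It thus suffices to show $|D(v)-D(u)|\le1$ for every side edge from $u$ to $v=(t,x)$. For $t=1$ we have $D(v)=|x|$ and $D(u)=|x\pm1|$. For $t\ge2$ let $p=(t-2,x)$. The diagonal edge offers $v$ a value of at least $D(p)$, and by induction so do the side edges. Hence $D(u)-1\le D(p)\le D(v)\le D(u)+1$.
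\end{proof}

\subsection{Strips and Estimates}
Renumber the positions as $[w]$, where $w=2n+1$. Set $b=\lceil n^{2/3}/\log n\rceil$ and $s=\lceil n/b\rceil=O(n^{1/3}\log n)$. The layers $0,b,2b,\dots,(s-1)b,n$ are called \emph{boundaries} $0,\dots,s$, and from now on $t$ numbers boundaries. \emph{Strip} $t$ lies between boundaries $t-1$ and $t$. Let $D_t(x)$ be the value of $D$ at position $x$ of boundary $t$. Let $M_t(y,x)$ be the distance across strip $t$ from position $y$ to position $x$. It is infinite if $|x-y|>b$. For $y<y'$ and $x<x'$ we have the Monge inequality
\begin{equation}\label{eq:monge}
M_t(y,x)+M_t(y',x')\le M_t(y,x')+M_t(y',x).
\end{equation}
Indeed, by planarity, paths from $y$ to $x'$ and from $y'$ to $x$ share a node, where we can exchange their tails.

Ordinary layer-by-layer dynamic programming gives two operations on a strip. A \emph{forward step} computes $\min_y\{F(y)+M_t(y,x)\}$ for all $x$ in an interval of length $\ell$, given $F$ on the positions within distance $b$ of the interval. It takes $O((\ell+b)b)$ time and $O(\ell+b)$ space. A \emph{backward step} computes all finite values $M_t(\cdot,x)$ for one $x$ in $O(b^2)$ time and $O(b)$ space.

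\begin{lemma}\label{lem:estimate}
In $O(n^2)$ time and $O(n^{5/6}\log n)$ space we can prepare constant-time access to estimates $\tilde D_t(x)$ such that $|\tilde D_t(x)-D_t(x)|\le\eta$ for all $t$ and $x$, where $\eta=O(\sqrt n)$ is a known integer.
\end{lemma}
\begin{proof}
To \emph{sample} a vector at spacing $g$ is to keep every $g$th entry and let the nearest kept entry stand in for each other one. By Lemma~\ref{lem:lip}, sampling an estimate of $D_t$ adds at most $g$ to its maximum error.

Let $g=\lceil n^{1/6}/\log n\rceil$ and $F_0=D_0$. We obtain $F_t$ from the sample of $F_{t-1}$ at spacing $g$ by forward steps on intervals of length $b$, and we sample it as it is produced. A forward step does not increase the maximum error, so $F_t$ has error at most $tg$. This takes $O(nb)$ time per strip, and only two samples of size $O(n/g)$ are held at a time. As $\tilde D_t$ we permanently keep a second sample of $F_t$, at spacing $\lceil\sqrt n\rceil$. These samples take $O(s\sqrt n)$ words in all, and $\eta=sg+\lceil\sqrt n\rceil=O(\sqrt n)$.
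\end{proof}

For position $x$ of boundary $t\ge1$, let
\[
\varphi_x(y)=D_{t-1}(y)+M_t(y,x),\qquad \tilde\varphi_x(y)=\tilde D_{t-1}(y)+M_t(y,x).
\]
Let $\pi_t(x)$ be the largest minimizer of $\varphi_x$. We do not know it in advance. However, one backward step gives us the \emph{guide}
\[
\rho_t(x)=\max\{\,y:\tilde\varphi_x(y)\le\min\tilde\varphi_x+2\eta\,\}.
\]

\begin{lemma}\label{lem:guide}
We have $\pi_t(x)\le\rho_t(x)$, $\varphi_x(\rho_t(x))\le D_t(x)+4\eta$, and $|\rho_t(x)-x|\le b$. The function $\rho_t$ is nondecreasing.
\end{lemma}
\begin{proof}
The finite values of $\varphi_x$ and $\tilde\varphi_x$ differ by at most $\eta$, and $\min\varphi_x=D_t(x)$ is finite. This gives the three inequalities. Now let $x<x'$, let $y'=\rho_t(x)$, and let $y$ minimize $\tilde\varphi_{x'}$. If $y\ge y'$, then $\rho_t(x')\ge y'$. Otherwise \eqref{eq:monge} gives
\[
\tilde\varphi_x(y)+\tilde\varphi_{x'}(y')\le\tilde\varphi_{x'}(y)+\tilde\varphi_x(y')\le\tilde\varphi_{x'}(y)+\tilde\varphi_x(y)+2\eta .
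\]
The middle sum is finite, so we may cancel $\tilde\varphi_x(y)$. Again $\rho_t(x')\ge y'$.
\end{proof}

The following lemma is the source of the saving. It is where we use that the costs are integers.

\begin{lemma}[Pruning Lemma]\label{lem:prune}
Let $Y$ be a set of positions $y\le\rho_t(x)$ whose values $D_{t-1}(y)$ are known. In $O(b^2+|Y|)$ time we can reduce $Y$ to at most $4\eta+1$ positions without discarding $\pi_t(x')$ for any $x'\ge x$.
\end{lemma}
\begin{proof}
Say that $y$ is \emph{dominated} if some $y'>y$ in $[w]$ has a finite value $\varphi_x(y')\le\varphi_x(y)$. In that case $\varphi_{x'}(y')\le\varphi_{x'}(y)$ for all $x'\ge x$. This is trivial if $x'=x$ or $\varphi_{x'}(y)=\infty$, and follows from \eqref{eq:monge} otherwise. So a dominated position is not $\pi_t(x')$.

Compute $\varphi_x$ on $Y$ by a backward step, and let $\lambda\ge D_t(x)$ be its least value there. Discard each $y$ for which $\varphi_x(y)$ is infinite or exceeds $\lambda+4\eta$. By Lemma~\ref{lem:guide} such a $y$ has $\varphi_x(y)>\varphi_x(\rho_t(x))$. Hence $y<\rho_t(x)$, and $y$ is dominated. At most $4\eta+1$ distinct values of $\varphi_x$ remain. For each of them keep only the largest position, which dominates the others. An array of size $4\eta+1=O(b)$ suffices for this.
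\end{proof}

\subsection{Choosing the Order of Evaluation}
Form a forest on the boundary nodes by making position $\rho_t(x)$ of boundary $t-1$ the parent of position $x$ of boundary $t$. Order roots and siblings by position. Since each $\rho_t$ is nondecreasing, the preorder traversal visits every boundary from left to right. A \emph{frontier} is a vector $c=(c_0,\dots,c_s)$ that counts the nodes of each boundary in some prefix of the preorder. Frontiers are totally ordered coordinatewise. A node comes after its parent and before the next node on its parent's boundary, and so for $t\ge1$
\begin{equation}\label{eq:front}
\rho_t(x)\le c_{t-1}\ \text{ for } x\le c_t,\qquad\quad \rho_t(x)\ge c_{t-1}\ \text{ for } x>c_t .
\end{equation}
Together with Lemma~\ref{lem:guide} this gives $|c_t-c_{t-1}|\le b+1$.

Consider the frontier just after the visit to position $x$ of boundary $t$. Its coordinates $c_0,\dots,c_t$ are the positions of the ancestors of that node. Further, $c_{t+1}=|\{z:\rho_{t+1}(z)<x\}|$, and $c_{l+1}=|\{z:\rho_{l+1}(z)\le c_l\}|$ for $l>t$. With binary search we can thus compute this frontier by $O(s\log n)$ backward steps.

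Let $S=\lceil n^{5/6}\rceil$. On each boundary whose number is a multiple of $\lceil S/b\rceil$, select the positions that are multiples of $S$. This selects $q=O((n/S)^2)=O(n^{1/3})$ nodes. We compute their frontiers, add $(0,\dots,0)$ and $(w,\dots,w)$, and sort the list. This takes $O(qsb^2\log n)=O(n^2)$ time, and the list occupies $O(qs)=O(S)$ words. Consecutive frontiers in the list differ by at most $S$ on the selected boundaries. On every boundary they therefore differ by at most $S+2(b+1)\lceil S/b\rceil=O(S)$.

\subsection{The Sweep}
We move through the list of frontiers. For each strip $t$ we keep a set $Y_t$ of at most $4\eta+1$ positions of boundary $t-1$, with their exact values. At frontier $c$ the invariant is that $Y_t\subseteq[1,c_{t-1}]$ and
\begin{equation}\label{eq:inv}
\text{for every } x>c_t,\quad \pi_t(x)\in Y_t\ \text{ or }\ \pi_t(x)>c_{t-1}.
\end{equation}
At the first frontier, empty sets satisfy it. To advance from $c$ to the next frontier $c'$, let $I_t=(c_t,c'_t]$. The values of $D_0$ on $I_0$ are the initial costs. For $t=1,\dots,s$ we do the following.
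\begin{enumerate}
\item Add $I_{t-1}$, with its values, to $Y_t$.
\item Make a forward step on $I_t$, with input $D_{t-1}$ on $Y_t$ and $\infty$ elsewhere.
\item If $c'_t=w$, empty $Y_t$. Otherwise apply the Pruning Lemma to $Y_t$ with $x=c'_t+1$.
\end{enumerate}
After line 1, the set $Y_t$ contains $\pi_t(x)$ for every $x>c_t$ with $\pi_t(x)\le c'_{t-1}$. For $x\in I_t$ we have $\pi_t(x)\le\rho_t(x)\le c'_{t-1}$ by Lemma~\ref{lem:guide} and \eqref{eq:front}. So line 2 computes $D_t$ exactly on $I_t$. In line 3 all of $Y_t$ is at most $c'_{t-1}\le\rho_t(c'_t+1)$, again by \eqref{eq:front}. The Pruning Lemma therefore applies, and \eqref{eq:inv} holds for $c'$. Every position of the last boundary lies in $I_s$ for some advance, so the sweep finds the optimal cost.

The sets $Y_t$ take $O(s\eta)=O(n^{5/6}\log n)$ words, and the current strip takes $O(S)$ more. As $S+\eta=O(b^2)$, one execution of lines 1--3 takes $O(|I_t|b+b^2)$ time. For each $t$ the intervals $I_t$ partition $[w]$ over the course of the sweep. The total time is thus $O(swb+qsb^2)=O(n^2)$.

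\subsection{Recovering the Alignment}
We use Hirschberg's divide and conquer~\cite{Hirschberg}. With each value computed in the sweep we carry the first grid node in a layer $\ge\lfloor n/2\rfloor$, if any, on a path attaining that value. This changes time and space by constant factors. By Lemma~\ref{lem:lip}, the node carried to $(|A|,|B|)$ lies on an optimal alignment. It splits the instance into two instances of total length at most $n/2+1$ each. We solve these one after the other in the same memory, writing the alignment from left to right and solving instances of constant size directly. The time satisfies $T(n)\le2T(n/2+1)+O(n^2)$, which gives $O(n^2)$, and the recursion adds $O(\log n)$ words. This completes the proof of Theorem~\ref{thm:fast}.

\end{document}
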